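\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\RG}{R\Gamma}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\can}{\operatorname{can}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\rig}{\mathrm{rig}}

\title{On the $K$-theory of isolated hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

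\begin{document}
\maketitle

\section{Introduction}
\noindent
Let $A$ be the local ring at a closed point $x$ of a scheme of finite type over a perfect field of characteristic $p>0$, and let $k$ be its residue field. Let $(S,\mm)$ be the henselization of $k[x_0,\dots,x_d]$ at the origin. We call $A$ an \emph{isolated hypersurface singularity of dimension $d$} if its henselization $A^h$ is isomorphic to $S/(f)$, where $f\in\mm^2$ and the ideal $(f,\partial_0f,\dots,\partial_df)$ is $\mm$-primary. For a regular local ring of dimension $d$ on such a scheme, $K_n$ is uniquely $p$-divisible when $n>d$ \cite{GL}. In these degrees the $p$-primary torsion subgroup $K_n(A)\{p\}$ is therefore entirely due to the singularity. We show that it vanishes in every second degree, and we determine its order in the remaining degrees when $k$ is finite.

The answer involves two geometric invariants. If $k$ is finite, the equation $f$ can be chosen to have an isolated critical point (Lemma~\ref{globalize}). Let $\Phi$ be the space of $\ell$-adic vanishing cycles of $f$ at the origin, where $\ell\neq p$. Let $\mu=\dim\Phi$, and let $\mu_1$ be the dimension of the largest subspace of $\Phi$ on which the inertia group acts unipotently. When the action is tame, $\mu$ is the Milnor number $\dim_kS/(\partial_0f,\dots,\partial_df)$. In general the two differ by the Swan conductor \cite[Exp.~XVI]{SGA7}.

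\begin{theorem}\label{main}
Let $A$ be an isolated hypersurface singularity of dimension $d$, and let $n>d$.
\begin{enumerate}
\item The group $K_n(A)\{p\}$ has finite exponent, and $K_n(A)$ is the direct sum of this group and a uniquely $p$-divisible group.
\item If $n\equiv d \pmod 2$, then $K_n(A)\{p\}=0$.
\item If $n\not\equiv d\pmod 2$ and $k=\FF_q$, then
\[
\#K_n(A)\{p\}=q^{((n+1)\mu-\mu_1)/2}.
\]
\end{enumerate}
\end{theorem}

\noindent There is no condition on $p$, and the monodromy may be wild. For curves the theorem takes the following form.

\begin{corollary}\label{curves}
Let $A$ be a reduced plane curve singularity with residue field $\FF_q$, with delta invariant $\delta$ and $b$ geometric branches. Then for all $r\geq1$
\[
K_{2r+1}(A)\{p\}=0,\qquad \#K_{2r}(A)\{p\}=q^{(2r+1)\delta-(r+1)(b-1)}.
\]
\end{corollary}

The vanishing in part (2) characterizes hypersurfaces.

\begin{corollary}\label{converse}
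Let $A$ be the local ring at an isolated singular point of a reduced scheme of finite type and pure dimension $d$ over a perfect field of characteristic $p$. Then $A$ is a hypersurface singularity if and only if $K_{d+2}(A)$ is $p$-divisible.
\end{corollary}

For weighted homogeneous equations we also find the structure of the groups. Give the variables positive weights, let $dx_j$ have the weight of $x_j$, and let $f\in k[x_0,\dots,x_d]$ be homogeneous of weight $D$ with an isolated critical point at the origin. Let $e_1,e_2,\dots$ be the weights of a homogeneous basis of $\Omega^{d+1}/df\wedge\Omega^d$. For $i,w\geq1$ put
\[
c_i(w)=\#\{\,l \mid w\equiv e_l \ (\mathrm{mod}\ D)\ \text{ and }\ w\leq e_l+(i-d-1)D\,\}.
\]

\begin{theorem}\label{graded}
Let $k$ be perfect, let $f$ be as above with $p\nmid D$, and let $A$ be the local ring of $f=0$ at the origin. If $(p-1)i\geq p(d+1)$, then
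\[
K_{2i-d-1}(A)\{p\}\cong\bigoplus_{w\geq1}W_{v_p(w)+1}(k)^{\oplus(c_i(w)-c_i(pw))}.
\]
\end{theorem}

Higher $K$-groups of singularities in characteristic $p$ have so far been computed one family at a time. Hesselholt and Madsen treated $k[x]/(x^D)$ \cite{HM}, and Hesselholt treated the node \cite{Hes}. The cusps $y^a=x^b$ were treated by Hesselholt and Nikolaus \cite{HN} and by Angeltveit \cite{AngCusp}. Speirs computed the groups for any number of coordinate axes \cite{Speirs}. From three axes on, both parities occur, in agreement with Corollary~\ref{converse}. In characteristic zero the corresponding calculations for curves go back to Geller, Reid and Weibel \cite{GRW}. All of the rings just listed are pointed monoid algebras, and the calculations depend on this. Theorem~\ref{main} recovers the vanishing and the orders found in \cite{HM,Hes,HN} in degrees $n>d$, and it applies to equations that admit no grading. As far as we know it is new even for plane curves. We do not determine the isomorphism type of the groups for a general $f$, and we do not treat degrees $n\leq d$ or mixed characteristic.

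We work with syntomic cohomology \cite{BMS}, as Sulyma did for truncated polynomial algebras \cite{Sul}. The closest precedent for part (2) is the even vanishing theorem for $K_*(\ZZ/p^n)$ of Antieau, Krause and Nikolaus \cite{AKN}. From them we take the idea of covering the top cohomology partly by the canonical map and partly by the Frobenius. For $\ZZ/p^n$, ratios of consecutive orders had been found by Angeltveit \cite{AngWitt}. Part (3) rests on a formula for zeta values of singular hypersurfaces. For smooth varieties that formula is Milne's \cite{Mil}; see \cite{Mor,Hys} for related extensions. The passage from small tubes to large ones in Section~\ref{rigid} is Dwork's trick.

\subsection{Overview}
Section~\ref{syntomic} reduces Theorem~\ref{main} to a statement about the complexes $\ZZ_p(i)(A)$. Section~\ref{vanishing} shows that modulo $p$ these lie in two degrees. In Section~\ref{rigid} we compare them with rigid cohomology, which removes one of the two degrees and gives a formula for the order. Section~\ref{cycles} rewrites that formula in terms of vanishing cycles, and Section~\ref{weights} proves Theorem~\ref{graded}. The appendix lists examples. Throughout, $m=d+1$, complexes are indexed cohomologically, and quotients of complexes are derived.

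\section{$K$-theory and syntomic cohomology}\label{syntomic}
\noindent
For an $\FF_p$-algebra or $\FF_p$-scheme, let $N^0$ be the $p$-complete derived de Rham--Witt complex and let $N^i$ be its Nygaard filtration, with $N^i=N^0$ for $i<0$. Let $L^j$ be the $j$th derived exterior power of the cotangent complex. The derived de Rham complex $\dR=N^0/p$ has an increasing exhaustive conjugate filtration $\Fil^c_i$ and a decreasing Hodge filtration $\Fil_H^i$. Both have graded pieces $L^i[-i]$. For $i\geq0$ there are maps
\[
t\colon N^{i+1}\to N^i,\qquad u\colon N^i\to N^{i+1},\qquad \can,\ \varphi_i\colon N^i\to N^0,
\]
where $\can=t^i$ and $\varphi=\varphi_0$ is the Frobenius. They satisfy
\[
tu=ut=p,\qquad \varphi_i\,t=p\,\varphi_{i+1},\qquad \varphi_{i+1}\,u=\varphi_i.
\]
We use the following two facts, which are the left Kan extensions of \cite[Lemmas 8.2 and 8.3]{BMS}.
\begin{itemize}
\item[(N1)] The cone of $t\colon N^{i+1}\to N^i$ is $\Fil^c_i$, and $\varphi_i$ reduces modulo $p$ to the composite $N^i\to\Fil^c_i\to\dR$.
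\item[(N2)] The cone of $u\colon N^{i-1}\to N^i$ is $\Fil^i_H$, and $\can$ reduces modulo $p$ to the composite $N^i\to\Fil_H^i\to\dR$.
\end{itemize}

The syntomic complex is $\ZZ_p(i)=\fib(\can-\varphi_i\colon N^i\to N^0)$, and $\FF_p(i)$ is its reduction modulo $p$. Since $\varphi_i$ is divisible by $p$ on $N^{i+1}$, we have
\begin{equation}\label{finite}
\FF_p(i)\simeq\fib\big((N^i/N^{i+1})/p\longrightarrow(N^0/N^{i+1})/p\big).
\end{equation}
Thus $\FF_p(i)$ is a finite extension of shifts of $L^0,\dots,L^i$. In particular it satisfies \'etale descent, commutes with filtered colimits, and is unaffected by Nygaard completion. On a smooth scheme over a perfect field it is the \'etale cohomology of $\Omega^i_{\log}[-i]$ \cite[Corollary 8.21]{BMS}. There it lies in degrees $\geq i$, and it vanishes if $i$ exceeds the dimension.

\begin{lemma}\label{local}
Let $x$ be an isolated singular point of a scheme $Y$ of finite type and dimension $d$ over a perfect field, let $A=\mathcal O_{Y,x}$, and let $i>d$. Then $\ZZ_p(i)(A)\simeq\ZZ_p(i)(A^h)$ is a direct summand of $\ZZ_p(i)(Y)$. It is all of $\ZZ_p(i)(Y)$ if $x$ is the only singular point.
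\end{lemma}
\begin{proof}
The sheaf $\ZZ_p(i)$ is supported on the singular locus, in which $x$ is open and closed. So the cohomology $\RG_x$ with supports in $x$ is a summand, and it equals $\ZZ_p(i)(A)$. By \'etale excision it depends only on $A^h$.
\end{proof}

Theorem~\ref{main} will be deduced from the following statement.

\begin{theorem}\label{synthm}
Let $A$ be an isolated hypersurface singularity of dimension $d$.
\begin{enumerate}
\item If $i\leq d$, then $\ZZ_p(i)(A)$ lies in degrees $\geq i$.
\item If $i>d$, then $\ZZ_p(i)(A)$ is concentrated in degree $d+1$, and the group $G_i=H^{d+1}(\ZZ_p(i)(A))$ has finite exponent.
\item If $i>d$ and $k=\FF_q$, then $\log_q\#G_i=(i-d/2)\mu-\mu_1/2$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Theorem~\ref{synthm}]
The residue fields of $A$ have $p$-rank at most $d$. By \cite[Theorem C]{CMM}, the cyclotomic trace $K_n(A;\ZZ_p)\to\TC_n(A;\ZZ_p)$ is therefore an isomorphism for $n\geq\max(d,1)$. The spectrum $\TC(A;\ZZ_p)$ has a complete filtration with graded pieces $\ZZ_p(i)(A)[2i]$, $i\geq0$, whose $i$th step is $(i-1)$-connective; see \cite[Theorem 1.12]{BMS} and \cite[Theorem G]{AMMN}. The pieces with $i\leq d$ have homotopy only in degrees $\leq d$. The piece with $i>d$ has the single homotopy group $G_i$, in degree $2i-d-1$. Hence for $n>d$
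\begin{equation}\label{KG}
K_n(A;\ZZ_p)\cong\begin{cases}G_i& n=2i-d-1,\\ 0& n\equiv d\pmod 2.\end{cases}
\end{equation}

Write $K_n=K_n(A)$ and consider the exact sequence
\[
0\to\Ext(\ZZ/p^\infty,K_n)\to K_n(A;\ZZ_p)\to\Hom(\ZZ/p^\infty,K_{n-1})\to0.
\]
The last term is torsion-free, so it vanishes for $n>d$. For such $n$ we obtain an exact sequence
\[
0\to\Hom(\ZZ[1/p],K_n)\to K_n\to K_n(A;\ZZ_p)\to\Ext(\ZZ[1/p],K_n)\to0.
\]
The outer terms are uniquely $p$-divisible, and the third term has finite $p$-power exponent. So the last term is zero and the remaining extension splits. Thus $K_n(A)\{p\}\cong K_n(A;\ZZ_p)$, and all three assertions follow from \eqref{KG}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{converse}]
One direction is Theorem~\ref{main}. If $A$ has embedding dimension $d+1$, then $A^h$ is the quotient of $S$ by a radical ideal of pure height one, which is principal. So if $A$ is not a hypersurface, its cotangent space $V$ has dimension at least $n=d+2$. We now use an argument of Geisser and Hesselholt \cite{GH}. The quotient of $A$ by the square of its maximal ideal is $B=k\oplus V$. The Dennis trace gives multiplicative maps
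\[
K_n(A)\to\HH_n(B/k)\to\operatorname{Tor}^B_n(k,k)=V^{\otimes n}.
\]
For $v_1,\dots,v_n$ in the maximal ideal and independent in $V$, the symbol $\{1+v_1,\dots,1+v_n\}$ maps to the antisymmetrization of $v_1\otimes\dots\otimes v_n$, up to sign. This is a non-zero element of an $\FF_p$-vector space.
\end{proof}

\section{Syntomic cohomology modulo $p$}\label{vanishing}

\subsection{The lowest degree}
Let $A^h=S/(f)$. Its cotangent complex is the two-term complex $(f)/(f^2)\to A^h\otimes\Omega^1_S$. Hence $L^j(A^h)[-j]$ is the complex of free modules
\begin{equation}\label{koszul}
A^h\gamma_j\longrightarrow A^h\gamma_{j-1}\otimes\Omega^1_S\longrightarrow A^h\gamma_{j-2}\otimes\Omega^2_S\longrightarrow\cdots,
\end{equation}
starting in degree $0$. Here $\gamma_a$ is the $a$th divided power of the class of $f$, terms with $a<0$ are omitted, and the differential is $df\wedge-$.

\begin{lemma}\label{depth}
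The complex $\FF_p(i)(A)$ lies in degrees $\geq\min(i,d)$.
\end{lemma}
\begin{proof}
The ring $A^h$ is Cohen--Macaulay of dimension $d$. So \eqref{koszul} shows that $\RG_x(L^j[-j])$ lies in degrees $\geq d$. The same then holds for $\RG_x$ of each $\Fil^c_a$, of their colimit $\dR$, and of $\Fil_H^i=\fib(\dR\to\dR/\Fil^i_H)$. Factoring $p$ as $ut$ exhibits $N^i/p$ as an extension of $\Fil^i_H$ by $\Fil^c_{i-1}$. Hence $\RG_x$ of $\FF_p(i)=\fib(N^i/p\to\dR)$ lies in degrees $\geq d$. The punctured spectrum of $A$ is essentially smooth, so there $\FF_p(i)$ lies in degrees $\geq i$. The localization sequence gives the claim.
\end{proof}

This proves part (1) of Theorem~\ref{synthm}.

\subsection{The highest degree}
\begin{proposition}\label{top}
For $i>d$ the complex $\ZZ_p(i)(A)$ lies in degrees $\leq d+1$.
\end{proposition}
\begin{proof}
By Lemma~\ref{local} we may replace $A$ by $S/(f)$. The derived de Rham complex of $A$ relative to $S$ is the divided power envelope $\mathcal D$ of $(f)$ in $S$, placed in degree $0$. The $b$th step of its Hodge filtration is spanned over $S$ by the $\gamma_s(f)$ with $s\geq b$. The $a$th step of its conjugate filtration is spanned by the $\gamma_{pj}(f)$ with $j\leq a$ \cite[Corollary 3.40 and Lemma 3.42]{Bha}. Since $\gamma_{pj+r}(f)$ is a unit times $f^r\gamma_{pj}(f)$ for $0\leq r<p$, this step contains all $\gamma_s(f)$ with $s<p(a+1)$.

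For a polynomial $S$-algebra $Q$, filter $\Omega^*_Q$ by the degree in $\Omega^*_S$. The last step is the subcomplex $\Omega^*_{Q/S}\otimes\Omega^m_S[-m]$. Its inclusion respects the stupid truncations and the canonical truncations. By left Kan extension we obtain the following. The complex $\dR(A)$ has a finite filtration with graded pieces $\mathcal D\otimes\Omega^j_S[-j]$ for $0\leq j\leq m$, and similarly for each $\Fil^i_H$. So these complexes lie in degrees $\leq m$, and there is a surjection
\[
\mathcal D\otimes_S\Omega^m_S\longrightarrow V:=H^m(\dR(A)).
\]
For $\omega\in\Omega^m_S$, the class of $\gamma_s(f)\omega$ comes from $H^m(\Fil_H^{b+m})$ if $s\geq b$. It comes from $H^m(\Fil^c_{a+m})$ if $s<p(a+1)$.

By $p$-completeness $N^0$ lies in degrees $\leq m$. By (N2) and induction, so does every $N^i$. Hence $\ZZ_p(i)$ lies in degrees $\leq m+1$, and by $p$-completeness it remains to show that
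\[
\can-\varphi_i\colon H^m(N^i)\longrightarrow V=H^m(N^0)/p
\]
is onto. Let $V'$ be its image. Modulo $p$ we have $(\can-\varphi_i)t=\can$ and $(\can-\varphi_i)u=-\varphi_{i-1}$. The maps
\[
H^m(N^{i+1})\to H^m(\Fil_H^{i+1}),\qquad H^m(N^{i-1})\to H^m(\Fil^c_{i-1})
\]
are onto, since $H^{m+1}(N^i)=0$. Therefore $V'$ contains the class of $\gamma_s(f)\omega$ whenever
\[
s\geq i-m+1\qquad\text{or}\qquad s<p(i-m).
\]
If $i>m$, every $s\geq0$ satisfies one of these conditions, and we are done.

If $i=m$, then $V'$ contains the classes with $s\geq1$. As $df\wedge\eta=d(f\eta)-f\,d\eta$, the group $V/V'$ is a quotient of the finite length module $\Omega^m_S/(f\Omega^m_S+df\wedge\Omega^d_S)$. On top forms of $S$, the map $\varphi_m$ lifts the inverse Cartier operator. By naturality for $S\to A$, the forms
\[
g\,dx_0\cdots dx_d\qquad\text{and}\qquad g^p(x_0\cdots x_d)^{p-1}dx_0\cdots dx_d
\]
have the same class in $V/V'$. The second vanishes to higher order than the first. Iterating, we find $V/V'=0$.
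\end{proof}

\section{Rigid cohomology and zeta values}\label{rigid}

\subsection{Projective models}
\begin{lemma}\label{globalize}
Let $A$ be an isolated hypersurface singularity.
\begin{enumerate}
\item $A^h$ is the henselization of a hypersurface $X\subset\PP^m_k$ at a $k$-point $x$.
\item If $k$ is finite, then $A^h\cong S/(f)$ for some $f$ with an isolated critical point. For any such $f$ there are forms $F,G$ of the same degree such that $X=V(F)$ is smooth away from $x$, $G(x)\neq0$, and $F/G$ is the image of $f$ under an automorphism of $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use finite determinacy. Let $J=(\partial_0f,\dots,\partial_df)$. If $h\in\mm J^2$, then $f+h$ is the image of $f$ under an automorphism of $S$. If $h\in\mm(J+(f))^2$, the same holds up to a unit. Both statements follow from Tougeron's form of Hensel's lemma \cite[\S5]{Art}, applied to $f(x+y)$ and to $(1+z)f(x+y)$ as functions of $y$ and $z$. So $f$ may be replaced by a polynomial, which proves (1).

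Let $k$ be finite, and let $y$ be the equation of the hyperplane at infinity. By Poonen's theorem \cite[Theorem 1.2]{Poo}, in every large degree $e$ there is a form $F$ such that $V(F)$ is smooth away from $x$ and $F/y^e$ has prescribed Taylor terms at $x$ up to a fixed order. There is also a form $G$ of degree $e$ with $V(G)$ smooth and $G(x)\neq0$. The pencil spanned by $F$ and $G$ then has only finitely many singular members, so $F/G$ has an isolated critical point at $x$. This proves the first claim in (2). For the second, take $G=y^e$.
\end{proof}

\subsection{Shrinking the tube}
Let $X\subset\PP^m_k$ be any hypersurface. It is a local complete intersection, so $N^0(X)$ is its crystalline cohomology, compatibly with $\varphi$; see \cite[Theorem 3.27]{Bha} and \cite[\S4.6]{BL}.

\begin{proposition}\label{dwork}
Let $\Lambda$ be a finite commutative $\QQ_p$-algebra and let $\lambda\in\Lambda$. The fibers of $1-\lambda\varphi$ on $N^0(X)\otimes_{\ZZ_p}\Lambda$ and on $\RG_\rig(X)\otimes_{\QQ_p}\Lambda$ are equivalent as complexes of $\Lambda$-modules.
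\end{proposition}
\begin{proof}
For maps of complexes $a\colon E\to E'$ and $b\colon E'\to E$, the map $a$ induces an equivalence
\begin{equation}\label{shift}
\fib(1-\lambda ba)\simeq\fib(1-\lambda ab).
\end{equation}
Indeed, $\lambda b$ induces an inverse, because $\lambda ba$ and $\lambda ab$ act as the identity on the respective fibers.

Let $P$ be the formal projective space over $W(k)$, with the Frobenius lift $\sigma$ that raises the coordinates to the $p$th power. Let $g$ be a lift of the equation of $X$. For $r\geq1$ let $[X]_r$ be the closed tube $|g|\leq|p|^{1/r}$ in the generic fiber of $P$. Let $E_r$ be its \v{C}ech--de Rham complex for the standard cover of $P$. These tubes exhaust the open tube of $X$, so $\RG_\rig(X)=R\varprojlim_sE_{p^s}$.

Since $\sigma^*g\equiv g^p \pmod p$, the map $\sigma$ carries $[X]_{pr}$ into $[X]_r$. So besides the restriction $E_{pr}\to E_r$ there is a map $\sigma^*\colon E_r\to E_{pr}$. Their two composites are the Frobenius endomorphisms of $E_r$ and $E_{pr}$. By \eqref{shift}, the tower of fibers of $1-\lambda\varphi$ on $E_{p^s}\otimes\Lambda$ is constant up to equivalence. Its limit is the fiber on $\RG_\rig(X)\otimes\Lambda$.

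The complex $N^0(X)[1/p]$ is computed by the \v{C}ech--de Rham complex $E$ of $\widehat{\mathcal D}[1/p]$, where $\widehat{\mathcal D}$ is the completed divided power envelope of $X$ in $P$ \cite[Theorem 7.23]{BO}. On each chart $g^p/p$ lies in $\widehat{\mathcal D}$, and $\gamma_s(g)=(p^s/s!)(g/p)^s$ is power-bounded on $[X]_1$. So the restriction $E_p\to E_1$ factors as
\[
E_p\xrightarrow{\ a\ }E\xrightarrow{\ b\ }E_1.
\]
The maps $\sigma^*ba$ and $a\sigma^*b$ are the Frobenius endomorphisms of $E_p$ and $E$, as one checks on the dense subrings $\mathcal O_P[1/p]$. A last application of \eqref{shift} finishes the proof.
\end{proof}

The groups $H^n_\rig(X)$ are finite-dimensional $F$-isocrystals \cite{Ber}, and their slopes lie between $0$ and $\dim X=d$ \cite{CLS}. For $i>d$ the operator $1-p^{-i}\varphi$ is therefore bijective on them. The map $\can$ becomes an equivalence after inverting $p$, and it identifies $\varphi_i$ with $p^{-i}\varphi$. So Proposition~\ref{dwork} gives
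\begin{equation}\label{rational}
\ZZ_p(i)(X)[1/p]=0\qquad(i>d).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{synthm}(2)]
By Lemma~\ref{depth} and Proposition~\ref{top}, the complex $\ZZ_p(i)(A)$ lies in degrees $d$ and $d+1$. Its $H^d$ is torsion-free, since $H^{d-1}(\FF_p(i)(A))=0$. By Lemmas~\ref{local} and~\ref{globalize} and by \eqref{rational}, both cohomology groups are torsion. Hence $H^d=0$. Finally, a derived $p$-complete torsion group has finite exponent.
\end{proof}

\subsection{The Euler characteristic}
Now let $k=\FF_q$, and let $v_q$ be the $p$-adic valuation with $v_q(q)=1$. For a complex $E$ with finite cohomology put $\chi_q(E)=\sum(-1)^j\log_q\#H^j(E)$. For a proper $k$-scheme $Y$ let $\chi(Y)$ be the $\ell$-adic Euler characteristic, and let $\det(Y)$ be the alternating product of the determinants of the geometric Frobenius on the groups $H^n(Y_{\bar k},\QQ_\ell)$. The zeta function satisfies
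\[
Z(Y,T)\sim\det(Y)^{-1}(-T)^{-\chi(Y)}\qquad(T\to\infty).
\]
So $\det(Y)\in\QQ^\times$, and both invariants can also be computed in rigid cohomology, by the trace formula of \cite{ELS}.

\begin{proposition}\label{index}
Let $X\subset\PP^m_k$ be a hypersurface, and let $\chi_{\mathrm{sm}}$ be the Euler characteristic of a smooth hypersurface of the same degree. For $i>d$ the complex $\ZZ_p(i)(X)$ has finite cohomology, and
\[
\chi_q(\ZZ_p(i)(X))=i\chi(X)-v_q(\det X)-(i-d/2)\chi_{\mathrm{sm}}.
\]
\end{proposition}
\begin{proof}
We deform $\can-\varphi_i$ to $\can$. Let $R=\ZZ_p\langle\lambda\rangle$ be the $p$-adic completion of $\ZZ_p[\lambda]$. It is a noetherian factorial domain of dimension $2$ whose maximal ideals have finite residue fields. Put
\[
\mathcal C=\fib\big(\can-\lambda\varphi_i\colon N^i(X)\,\widehat\otimes\,R\to N^0(X)\,\widehat\otimes\,R\big).
\]
The argument for \eqref{finite} applies to $\mathcal C/p$. The groups $H^*(X,L^j)$ are finite and almost all zero for each $j$, so $\mathcal C/p$ is perfect over $\FF_p[\lambda]$. Hence $\mathcal C$ is perfect over $R$.

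Let $\mathcal C'$ be the fiber of $1-\lambda p^{-i}\varphi$ on $\RG_\rig(X)\otimes_{\QQ_p}R[1/p]$. The ring $R[1/p]$ is a principal ideal domain, and its proper quotients are finite over $\QQ_p$. By Proposition~\ref{dwork}, the perfect complexes $\mathcal C[1/p]$ and $\mathcal C'$ have equivalent reductions modulo every power of every maximal ideal. These reductions determine the ranks of the cohomology modules and the lengths of their torsion at each maximal ideal. So the modules $H^j(\mathcal C)$ are torsion, and their supports contain neither of the primes $(\lambda)$ and $(\lambda-1)$.

Let $\theta_j\in R$ generate the characteristic ideal of $H^j(\mathcal C)$, and put $\theta=\prod\theta_j^{(-1)^j}$. Up to a unit of $R[1/p]$, the comparison with $\mathcal C'$ and the trace formula give
\[
\theta=\prod_n\det\nolimits_{\QQ_p}\big(1-\lambda p^{-i}\varphi\mid H^n_\rig(X)\big)^{(-1)^{n+1}}=Z(X,\lambda^aq^{-i}),\qquad q=p^a.
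\]
A unit of $R[1/p]$ has the same valuation at $\lambda=0$ and $\lambda=1$. Hence
\[
v_q(\theta(1))-v_q(\theta(0))=v_q(Z(X,q^{-i})).
\]

For $\lambda_0\in\{0,1\}$ we have $\chi_q(\mathcal C/(\lambda-\lambda_0))=v_q(\theta(\lambda_0))$. Indeed, both sides are additive, so it suffices to check this for a module $R/\mathfrak p$ with $\mathfrak p\neq0,(\lambda-\lambda_0)$. If $\mathfrak p$ is principal it is clear, and if $\mathfrak p$ is maximal both sides vanish. At $\lambda_0=1$ we get the complex $\ZZ_p(i)(X)$, and at $\lambda_0=0$ we get $(N^0(X)/N^i(X))[-1]$. Using (N1) we conclude that
\[
\chi_q(\ZZ_p(i)(X))=v_q(Z(X,q^{-i}))-\epsilon_i,\qquad \epsilon_i=\sum_{j<i}(-1)^j(i-j)\,\chi(X,L^j).
\]

Each Frobenius eigenvalue $\alpha$ has $v_q(\alpha)\leq d<i$, so $v_q(1-\alpha q^{-i})=v_q(\alpha)-i$. Thus $v_q(Z(X,q^{-i}))=i\chi(X)-v_q(\det X)$.

It remains to find $\epsilon_i$. If $X$ has degree $e$, then $L^j[-j]$ is a complex with terms $\Omega^s_{\PP^m}|_X(-(j-s)e)$. So $\epsilon_i$ depends only on $i$, $m$ and $e$, and it may be computed for a smooth hypersurface $X'$ over any finite field. There $\ZZ_p(i)(X')=0$, and Poincar\'e duality gives $v_q(\det X')=d\chi_{\mathrm{sm}}/2$. Hence $\epsilon_i=(i-d/2)\chi_{\mathrm{sm}}$.
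\end{proof}

\section{Vanishing cycles}\label{cycles}
\noindent
Let $k=\FF_q$, let $f$ have an isolated critical point, and choose $F$, $G$ and $X=V(F)$ as in Lemma~\ref{globalize}(2).

\begin{lemma}\label{topology}
We have
\begin{equation}\label{invariants}
\mu=(-1)^d\big(\chi_{\mathrm{sm}}-\chi(X)\big),\qquad \mu_1=(-1)^d\big(d\chi(X)-2v_q(\det X)\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal X\subset\PP^m\times\mathbb A^1$ be the family $F=zG$. Near $x$ it is the graph of $F/G$. So $\mathcal X$ is smooth over $k$ in a neighborhood of the special fiber $X$, and there $\mathcal X\to\mathbb A^1$ is smooth except at $x$. In particular the generic fiber is smooth. Pass to the strict henselization of $\mathbb A^1$ at $0$, with generic point $\eta$ and inertia group $I$, and put $H=\RG(\mathcal X_{\bar\eta},\QQ_\ell)$. The vanishing cycles are concentrated at $x$ in degree $d$ \cite{Ill}, so there is a triangle
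\[
\RG(X_{\bar k},\QQ_\ell)\longrightarrow H\longrightarrow\Phi[-d].
\]
This gives the formula for $\mu$. Let $H_1$ denote the part of the cohomology of $H$ on which $I$ acts unipotently. Since $I$ acts trivially on the first term, we also get $\chi(H_1)=\chi(X)+(-1)^d\mu_1$.

Now take determinants of Frobenius in the localization triangle
\[
\RG_X(\mathcal X,\QQ_\ell)\longrightarrow\RG(X_{\bar k},\QQ_\ell)\longrightarrow\RG(\mathcal X_\eta,\QQ_\ell)=\RG(I,H).
\]
By Poincar\'e duality on the smooth $m$-dimensional variety around $X$, the first term is $\RG(X_{\bar k},\QQ_\ell)^\vee(-m)[-2m]$. Its determinant is $q^{m\chi(X)}\det(X)^{-1}$. The last term is assembled from the kernels and cokernels of the monodromy operator $H_1\to H_1(-1)$, so its determinant is $q^{-\chi(H_1)}$. Therefore
\[
\det(X)^2=q^{m\chi(X)-\chi(H_1)}=q^{d\chi(X)-(-1)^d\mu_1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{synthm}(3)]
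By Lemma~\ref{local} and part (2) of the theorem, $\chi_q(\ZZ_p(i)(X))=(-1)^{d+1}\log_q\#G_i$. By Proposition~\ref{index} and Lemma~\ref{topology}, this number is
\[
(i-d/2)\big(\chi(X)-\chi_{\mathrm{sm}}\big)+(-1)^d\mu_1/2=(-1)^{d+1}\big((i-d/2)\mu-\mu_1/2\big).\qedhere
\]
\end{proof}

This completes the proof of Theorem~\ref{main}. The orders $\#G_i$ determine $\mu$ and $\mu_1$, so these numbers do not depend on the choice of $f$. Comparing with Proposition~\ref{index} for all $i>d$, we also see that \eqref{invariants} holds for every projective hypersurface $X$ whose only singular point has henselization $A^h$.

\begin{proof}[Proof of Corollary~\ref{curves}]
Let $X$ be a plane curve of this kind, with normalization $\widetilde X$. Then $\chi(X)=\chi(\widetilde X)-(b-1)$ and $\chi_{\mathrm{sm}}=2\chi(\mathcal O_X)=\chi(\widetilde X)-2\delta$. Moreover $\det(X)^2=\det(\widetilde X)^2=q^{\chi(\widetilde X)}$. So \eqref{invariants} gives $\mu=2\delta-b+1$ and $\mu_1=b-1$, and we apply Theorem~\ref{main}.
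\end{proof}

\section{The weighted homogeneous case}\label{weights}
\noindent
In this section $k$ is any perfect field of characteristic $p$, $f$ is as in Theorem~\ref{graded}, and $B=k[x_0,\dots,x_d]/(f)$. The origin $x$ is the only singular point of $B$. Let $\nu$ be the sum of the weights of the variables. The partial derivatives of $f$ form a regular sequence, so $\nu\leq e_l\leq mD-\nu$. Let $h(w)$ be the number of $l$ with $e_l\equiv w\pmod D$. For each such $l$ put
\[
j_l(w)=m+(w-e_l)/D.
\]
Thus $c_i(w)$ counts those $l$ for which $j_l(w)\leq i$.

The grading makes $\RG_x(N^i)$ a $p$-completed direct sum of weight pieces, which we denote by $C^i_w$. The maps $t$ and $u$ preserve weights, and $\varphi_i$ multiplies them by $p$. We have $\ZZ_p(i)(k)=0$ for $i\geq 1$, so $\ZZ_p(i)(B)$ lies in positive weights. Hence for $i>d$
\begin{equation}\label{sum}
\ZZ_p(i)(A)\simeq\fib\Big(\can-\varphi_i\colon\widehat{\bigoplus_{w\geq1}}\,C^i_w\longrightarrow\widehat{\bigoplus_{w\geq1}}\,C^0_w\Big).
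\end{equation}

\subsection{Hodge cohomology with supports}
Let $\iota$ be contraction with the Euler vector field.

\begin{lemma}\label{hodge}
For $w\geq1$, the weight $w$ part of $\bigoplus_j\RG_x(L^j[-j])$ lies in degrees $d$ and $d+1$. Its $H^{d+1}$ has a basis with one element in the summand $j=j_l(w)$ for each $l$ with $e_l\equiv w\pmod D$. The map $\iota\colon H^{d+1}\to H^d$ is an isomorphism, and it lowers $j$ by one.
\end{lemma}
\begin{proof}
Extend the complex \eqref{koszul} for $B$ by restoring the terms $B\gamma_a\otimes\Omega^{j-a}$ with $a<0$, where $\gamma_a$ has weight $aD$. The local cohomology $H^d_x(B)$ has weights $\leq D-\nu$, and the generators of $\Omega^{j-a}$ have weights $\leq\nu$. So the restored terms contribute to $\RG_x$ only in weights $\leq0$.

The extended complex is the cone of multiplication by $f$ on the Koszul complex $(\Omega^*,df\wedge-)$ of the polynomial ring. That complex resolves $M=\Omega^m/df\wedge\Omega^d$, which has finite length and is killed by $f$, by Euler's identity. So the extended complex agrees with its $\RG_x$. Its cohomology is $M\gamma_{j-m}$ in degree $d+1$ and a copy of $M$ in degree $d$. The latter identification sends a cycle $\eta$ to $(df\wedge\eta)/f$. For a top form $\omega$ we have $df\wedge\iota\omega=Df\omega$, and $D$ is a unit in $k$. The lemma follows.
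\end{proof}

\subsection{The Nygaard filtration in one weight}
\begin{lemma}\label{oneweight}
Let $w\geq1$ and $v=v_p(w)$. The complex $C^i_w$ is concentrated in degree $d+1$, with cohomology
\[
W_{v+1}(k)^{\oplus c_i(w)}\oplus W_v(k)^{\oplus(h(w)-c_i(w))},
\]
where $c_0(w)=0$. If $c_i(w)=0$, then $\can\colon C^i_w\to C^0_w$ is an equivalence. If $c_i(w)=h(w)$, then $\varphi_i\colon C^i_w\to C^0_{pw}$ is an equivalence. Moreover $h(pw)=h(w)$.
\end{lemma}
\begin{proof}
Regard $C=\bigoplus_iC^i_w$ as a graded module over $\mathcal R=W(k)[u,t]/(ut-p)$. Then $C\otimes_{\mathcal R}k$ is the complex of Lemma~\ref{hodge}. The map $t$ is an equivalence for $i\ll0$. The map $u$ is an equivalence for $i\gg0$: the complex $\Fil^i_H$ vanishes on the smooth locus for $i>d$, and it vanishes in weight $w$ on $B$ for large $i$.

Degreewise $p$-complete modules with these two properties satisfy Nakayama's lemma: if $C\otimes k$ lies in degrees $\leq n$, then so does $C$. One sees this first for $C/t$ and $C/u$ by induction on $i$, then for $C/p$, and then for $C$. We may therefore lift a basis of $H^{d+1}(C\otimes k)$ to $C$. The cone of the resulting map from a free module is again free, placed in degree $d$. This gives a finite free graded module $P$ and a map $\pi\colon C\to P[-d]$ that induces an isomorphism on $H^d(-\otimes k)$.

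The weight $w$ part of the Nygaard filtered de Rham--Witt complex of $k[s^{\pm1}]$ is
\[
E=\big(\mathcal R\cdot s^w\xrightarrow{\ wt\ }\mathcal R\cdot s^w\dlog s\big),
\]
with generators of Nygaard degrees $0$ and $1$. The coaction $B\to B[s^{\pm1}]$ defined by the grading and the K\"unneth formula give a map $C\to C\otimes_{\mathcal R}E$. Modulo $(u,t)$ it is $\omega\mapsto s^w(\omega+\dlog s\wedge\iota\omega)$. By Lemma~\ref{hodge} and Nakayama's lemma, its composite with $\pi$ is an equivalence
\[
C\simeq P\otimes_{\mathcal R}E[-d].
\]
The generators of $P$ have Nygaard degrees $j_l(w)-1\geq0$. In Nygaard degree $i$ the complex $E$ has only $H^1$, which is $W(k)/pw$ for $i\geq1$ and $W(k)/w$ for $i\leq0$. This proves the first assertion, and also the assertion about $\can$.

If $c_i(w)=h(w)$, then $u\colon C^{i'}_w\to C^{i'+1}_w$ is an equivalence for all $i'\geq i$. Since $\varphi_{i'+1}u=\varphi_{i'}$, we may assume that $i$ is large. Then $C^i_w/p=C^i_w/tC^{i+1}_w$. By (N1), $\varphi_i$ identifies this with the weight $pw$ part of $\RG_x(\Fil^c_i)$, which is all of $C^0_{pw}/p$ for large $i$. So $\varphi_i$ is an equivalence. Comparing its source and target for large $i$ gives $h(pw)=h(w)$.
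\end{proof}

\subsection{Summing over the weights}
\begin{proof}[Proof of Theorem~\ref{graded}]
The complex \eqref{sum} splits according to the chains $w_v=p^vw_0$, $v\geq0$, with $p\nmid w_0$. Fix a chain. If $c_i(pw)>0$, then $pw<iD$. The hypothesis on $i$ gives $w<(i-m)D$, and so $c_i(w)=h(w)$.

Let $r$ be the largest index with $c_i(w_r)>0$, or $r=-1$ if there is none. For $v>r$ the map $\can$ is an equivalence on $C^i_{w_v}$. For large $v$ the map $\varphi_i$ is divisible by $p$ on $C^i_{w_v}$, since then $C^i_{w_v}\simeq C^{i+1}_{w_v}$. Hence $\can-\varphi_i$ is an equivalence on the part $v>r$, as one checks modulo $p$, and this part may be discarded.

What remains is a map $\bigoplus_{v\leq r}C^i_{w_v}\to\bigoplus_{v\leq r}C^0_{w_v}$. Here $C^0_{w_0}=0$, and $\varphi_i\colon C^i_{w_v}\to C^0_{w_{v+1}}$ is an equivalence for $v<r$. So the restriction of the map to $\bigoplus_{v<r}C^i_{w_v}$ is an equivalence, and its fiber is $C^i_{w_r}$ if $r\geq0$. The chain therefore contributes
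\[
W_{r+1}(k)^{\oplus c_i(w_r)}\oplus W_r(k)^{\oplus(h(w_r)-c_i(w_r))}
\]
to $G_i$. Since $c_i(w_v)=h(w_v)=h(w_r)$ for $v<r$, this is the sum of the terms in Theorem~\ref{graded} that belong to the chain. We conclude by \eqref{KG}.
\end{proof}

\section{Appendix: examples}
\noindent
The table gives $\mu$ and $\mu_1$ for some families. The values hold in every characteristic, and Theorem~\ref{main} turns each row into the orders of the $K$-groups.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|}
\hline
singularity & $d$ & $\mu$ & $\mu_1$\\
\hline
$x^D=0$ & $0$ & $D-1$ & $0$\\
$y^a=x^b$ with $a,b$ coprime & $1$ & $(a-1)(b-1)$ & $0$\\
ordinary plane point of multiplicity $b$ & $1$ & $(b-1)^2$ & $b-1$\\
rational double point $A_l$, $D_l$ or $E_l$ & $2$ & $l$ & $0$\\
cone over a smooth plane curve of degree $e$ & $2$ & $(e-1)^3$ & $(e-1)(e-2)$\\
\hline
\end{tabular}
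\end{center}

All rows follow from \eqref{invariants}. The first is immediate, and the next two are cases of the proof of Corollary~\ref{curves}.

For a rational double point, let $Y\to X$ be the minimal resolution. It is crepant and $\chi(\mathcal O_Y)=\chi(\mathcal O_X)$, so Noether's formula gives $\chi(Y)=\chi_{\mathrm{sm}}$. In addition $\chi(Y)=\chi(X)+l$ and $\det(Y)=\pm q^l\det(X)$. This gives the fourth row, including the non-classical forms in characteristics $2$, $3$ and $5$.

For the last row, let $X$ be the projective cone over the curve $Z$. Then $\chi(X)=\chi(Z)+1$, $\det(X)^2=q^{3\chi(Z)}$ and $\chi_{\mathrm{sm}}=e^3-4e^2+6e$, where $\chi(Z)=3e-e^2$.

\begin{thebibliography}{99}
\bibitem{AngWitt} V.~Angeltveit, \emph{On the algebraic $K$-theory of Witt vectors of finite length}, arXiv:1101.1866.
\bibitem{AngCusp} V.~Angeltveit, \emph{Picard groups and the $K$-theory of curves with cuspidal singularities}, preprint, 2019.
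\bibitem{AKN} B.~Antieau, A.~Krause and T.~Nikolaus, \emph{On the $K$-theory of $\ZZ/p^n$}, arXiv:2405.04329.
\bibitem{AMMN} B.~Antieau, A.~Mathew, M.~Morrow and T.~Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. 171 (2022).
\bibitem{Art} M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).
\bibitem{Ber} P.~Berthelot, \emph{Finitude et puret\'e cohomologique en cohomologie rigide}, Invent. Math. 128 (1997).
\bibitem{BO} P.~Berthelot and A.~Ogus, \emph{Notes on crystalline cohomology}, Princeton University Press, 1978.
\bibitem{Bha} B.~Bhatt, \emph{$p$-adic derived de Rham cohomology}, arXiv:1204.6560.
\bibitem{BL} B.~Bhatt and J.~Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.
\bibitem{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 129 (2019).
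\bibitem{CLS} B.~Chiarellotto and B.~Le~Stum, \emph{Pentes en cohomologie rigide et $F$-isocristaux unipotents}, Manuscripta Math. 100 (1999).
\bibitem{CMM} D.~Clausen, A.~Mathew and M.~Morrow, \emph{$K$-theory and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. 34 (2021).
\bibitem{SGA7} P.~Deligne and N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique} (SGA 7 II), Lecture Notes in Math. 340, Springer, 1973.
\bibitem{ELS} J.-Y.~\'Etesse and B.~Le~Stum, \emph{Fonctions $L$ associ\'ees aux $F$-isocristaux surconvergents I}, Math. Ann. 296 (1993).
\bibitem{GH} T.~Geisser and L.~Hesselholt, \emph{On a conjecture of Vorst}, Math. Z. 270 (2012).
\bibitem{GL} T.~Geisser and M.~Levine, \emph{The $K$-theory of fields in characteristic $p$}, Invent. Math. 139 (2000).
\bibitem{GRW} S.~Geller, L.~Reid and C.~Weibel, \emph{The cyclic homology and $K$-theory of curves}, J. Reine Angew. Math. 393 (1989).
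\bibitem{Hes} L.~Hesselholt, \emph{On the $K$-theory of the coordinate axes in the plane}, Nagoya Math. J. 185 (2007).
\bibitem{HM} L.~Hesselholt and I.~Madsen, \emph{Cyclic polytopes and $K$-theory of truncated polynomial algebras}, Invent. Math. 130 (1997).
\bibitem{HN} L.~Hesselholt and T.~Nikolaus, \emph{Algebraic $K$-theory of planar cuspidal curves}, Contemp. Math. 749 (2020).
\bibitem{Hys} L.~Hyslop, \emph{Special values without semi-simplicity via $K$-theory}, preprint.
\bibitem{Ill} L.~Illusie, \emph{Perversit\'e et variation}, Manuscripta Math. 112 (2003).
\bibitem{Mil} J.~S.~Milne, \emph{Values of zeta functions of varieties over finite fields}, Amer. J. Math. 108 (1986).
\bibitem{Mor} B.~Morin, \emph{Milne's correcting factor and derived de Rham cohomology}, Doc. Math. 21 (2016).
\bibitem{Poo} B.~Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. 160 (2004).
\bibitem{Speirs} M.~Speirs, \emph{On the $K$-theory of coordinate axes in affine space}, arXiv:1901.08550.
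\bibitem{Sul} Y.~Sulyma, \emph{Floor, ceiling, slopes, and $K$-theory}, Ann. $K$-Theory 8 (2023).
\end{thebibliography}

\end{document}
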